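\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks

\newcommand{\ve}{\varepsilon}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathfrak M}
\newcommand{\mm}{\mathfrak m}
\newcommand{\SSS}{\mathfrak S}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\DeclareMathOperator{\hgt}{ht}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem*{MLem}{Main Lemma}
\newtheorem*{Cor}{Corollary}

\numberwithin{equation}{section}
\numberwithin{Lem}{section}

\begin{document}

\title{\normalsize\bf The explicit formula for the Goldbach and Generalized
Twin Prime Problems on the whole circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
\label{s:1}

The circle method expresses the number of solutions of $p+p'=m$, or of
$p-p'=m$, as an integral over $\TT=\mathbb R/\ZZ$. The explicit formula of
Pintz \cite{Pin} evaluates the part of this integral which belongs to the
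major arcs. In the present work we let the major arcs grow until they cover
$\TT$, and show that the formula survives for all but $O(X^{1/4+\ve})$
values of $m\le X$.

Let $X$ be a large integer, $\LL=\log X$, $e(u)=e^{2\pi iu}$ and
\begin{equation}
S(\alpha)=\sum_{p\le X}\log p\;e(p\alpha),\qquad
\MM(P)=\bigcup_{q\le P}\ \bigcup_{(a,q)=1}
\Big[\frac aq-\frac P{qX},\frac aq+\frac P{qX}\Big]\subseteq\TT .
\label{eq:1.1}
\end{equation}
The contributions of the major arcs to the two problems are
\begin{equation}
R_1(m,P)=\int\limits_{\MM(P)}S(\alpha)^2e(-m\alpha)\,d\alpha,\quad
R_1'(m,P)=\int\limits_{\MM(P)}|S(\alpha)|^2e(-m\alpha)\,d\alpha .
\label{eq:1.2}
\end{equation}
Extending the work of Montgomery and Vaughan \cite{MV}, Pintz
\cite[Theorem~1]{Pin} evaluated \eqref{eq:1.2} for suitable $P$ up to
$X^{4/9-\ve}$. (He omits the primes below $X^{1-\ve_0}$, which is
immaterial here.) His formula has one term for each pair of singularities of
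the functions $L'/L$ with real part at least $1-H/\LL$, where $H$ is a large
constant. Its principal error term is $O(\SSS(m)Xe^{-cH})$, where
\[
\SSS(m)=\prod_{p\mid m}\Big(1+\frac1{p-1}\Big)
\prod_{p\nmid m}\Big(1-\frac1{(p-1)^2}\Big).
\]
When the pole of $\zeta(s)$ is the only such singularity, the formula becomes
\begin{equation}
R_1(m,P)=\SSS(m)m+\text{error},\qquad
R_1'(m,P)=\SSS(m)(X-m)+\text{error}.
\label{eq:1.3}
\end{equation}

The zero-free half-plane of OpenAI \cite{OAI1} shows that this is always the
case for large $X$, a fact exploited by Pintz and Alth\"ofer \cite{PA}. From
the same half-plane Li and Liu \cite{LL} obtained a smoothed form of the
first formula in \eqref{eq:1.3} for $P=X^\kappa$, $\kappa<9/20$ (see
\cite[Theorem~C]{ACPP}). In November 2026 Alp\"oge, working with Claude, gave
a formally verified proof of the Riemann Hypothesis for all Dirichlet
$L$-functions (GRH); see Banks \cite[Theorem~1.1]{Ban}. Given GRH, a
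classical argument yields \eqref{eq:1.3} for every $m\le X$ as long as
$P\le X^{1/2}\LL^{-4}$ (Lemma~\ref{l:5.1}).

These arcs still have total measure $O(\LL^{-8})$, whereas
$\MM(X^{1/2})=\TT$ by Dirichlet's approximation theorem. At $P=X^{1/2}$ the
formulas \eqref{eq:1.3} are the Hardy--Littlewood conjectures, so in the
remaining range the question is how many $m$ have to be excluded. The method
of Hardy and Littlewood \cite{HL} excludes $O(X^{1/2+\ve})$ values under
GRH. The fourth moment estimate of Li and Liu (see \cite[Theorem~B]{ACPP})
reaches the same exponent from a zero-free half-plane. We know of no smaller
exponent for the asymptotic formula in the literature.

The exponent $1/2$ comes from Bessel's inequality and the bound
$X^{3/4+\ve}$ for $S(\alpha)$ on the minor arcs. We use no pointwise bound
for $S(\alpha)$. Like Br\"udern, Kawada and Wooley \cite{BKW}, we introduce
the exponential sum over the exceptional numbers. We then show that
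$|S(\alpha)|^2$ has little mass where that sum is large.

If there are more than $X^{1/4+\ve}$ exceptions, a bilinear estimate allows
us to sift out all primes up to $X^{1/4}$ (Section~\ref{s:8}). This step is
related to the work of Mikawa \cite{Mik}, Perelli and Pintz \cite{PP} and
Matom\"aki, Radziwi\l\l\ and Tao \cite{MRT} on averages over $m$ in an
interval, but here $m$ runs through an arbitrary set. The products of three
large primes survive the sieve, and they are the main difficulty. We regard
the equation $ab-a'b'=h$ as an edge between the lattice points $(a,b')$ and
$(a',b)$. The closed walks of length four in this graph can be counted by
Pl\"ucker's relation, and the invariance of the graph under a shear brings in
the large sieve (Section~\ref{s:9}). A graph of lattice points joined
according to their determinant, in that case a small one, is also used in
OpenAI's work \cite{OAI2} on the prime factors of $p-1$.

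\section{Statement of results}
\label{s:2}

We use GRH, that is, the theorem quoted above that every zero of every
Dirichlet $L$-function in the strip $0<\mathrm{Re}\,s<1$ has real part $1/2$.
All our results depend on it, and it enters only through Lemma~\ref{l:4.1}.

Let $C$ be a sufficiently large absolute constant and put
\begin{equation}
\Xi=\frac{X(\log\log X)^8}{\log X}.
\label{eq:2.1}
\end{equation}
We denote by $\mathcal E(X)$ the set of positive integers $m\le X$ for which
at least one of the inequalities
\begin{equation}
|R_1(m,P)-\SSS(m)m|\le C\,\Xi,\qquad
|R_1'(m,P)-\SSS(m)(X-m)|\le C\,\Xi
\label{eq:2.2}
\end{equation}
fails for at least one $P\in[X^{2/5},X^{1/2}]$.

\begin{Thm}
\label{t:1}
For every $\ve>0$ we have $|\mathcal E(X)|\ll_\ve X^{1/4+\ve}$.
\end{Thm}

The choice $P=X^{1/2}$ gives the

\begin{Cor}
For all but $O_\ve(X^{1/4+\ve})$ positive integers $m\le X$ we have
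\begin{align*}
\sum_{p+p'=m}\log p\log p'&=\SSS(m)m+O(\Xi),\\
\sum_{\substack{p-p'=m\\ p\le X}}\log p\log p'&=\SSS(m)(X-m)+O(\Xi).
\end{align*}
\end{Cor}

Theorem~\ref{t:1} is the case $s=1$ of a more general result, which shows
that a large set of exceptions must satisfy many additive relations. Let
$T_s(\mathcal F)$ be the number of solutions of
$m_1+\dots+m_s=m_{s+1}+\dots+m_{2s}$ with all $m_i\in\mathcal F$.

\begin{Thm}
\label{t:2}
Let $s\ge1$ be an integer and $\ve>0$. Every set
$\mathcal F\subseteq\mathcal E(X)$ satisfies
\[
|\mathcal F|^{2s}\ll_{s,\ve}X^{1/4+\ve}\,T_s(\mathcal F).
\]
\end{Thm}

\begin{Thm}
\label{t:3}
If $\phi\in\ZZ[x]$ has degree $k\ge2$, then
$|\mathcal E(X)\cap\phi(\ZZ)|\ll_{k,\ve}X^{1/8+\ve}$.
\end{Thm}

In terms of $N=X^{1/k}$, Theorem~\ref{t:3} gives the exponents $1/4$, $3/8$
and $1/2$ for $k=2,3,4$. Alth\"ofer, Chen, Perelli and Pintz \cite{ACPP}
obtained $1/2$, $5/8$ and $3/4$ for the existence of a Goldbach
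representation.

\section{Notation}
\label{s:3}

We put $\LL_2=\log\LL$ and
\begin{equation}
z=X^{1/4},\qquad y=\exp(\LL_2^2),\qquad D=\exp(\LL_2^4),\qquad
\mm=\TT\setminus\MM(X^{2/5}).
\label{eq:3.1}
\end{equation}
Thus $y$ exceeds every fixed power of $\LL$, while $D=X^{o(1)}$.

We write $\widehat f(\alpha)=\sum_nf(n)e(n\alpha)$ and
$T(\eta)=\sum_{1\le n\le X}e(n\eta)$. The distance of $\alpha$ from the
nearest integer is $\|\alpha\|$, and $\|\cdot\|_2$ is the norm of $L^2(\TT)$
or of $\ell^2$. By Parseval's identity, $\|S\|_2^2\ll X\LL$.

The divisor function is $\tau(n)$. The least prime factor of $n$ is $p(n)$,
with $p(1)=\infty$, and $\rho(n,u)$ is $1$ if $p(n)>u$ and $0$ otherwise. A
dash restricts a sum to reduced residue classes. For non-zero integers
$h_1,h_2$ let
\[
\hgt(h_1,h_2)=\frac{\max(|h_1|,|h_2|)}{\gcd(h_1,h_2)}.
\]

\section{Auxiliary results}
\label{s:4}

The first lemma is a standard consequence of GRH (cf.\ \cite{KPP}).

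\begin{Lem}
\label{l:4.1}
Let $\Delta(q,a,\eta)=S(a/q+\eta)-\mu(q)T(\eta)/\varphi(q)$. For $q\le X^3$
and $0<\xi\le1/2$ we have
\[
\sideset{}{'}\sum_{a\bmod q}\int_{-\xi}^{\xi}|\Delta(q,a,\eta)|^2\,d\eta
\ll q\xi X\LL^4 .
\]
\end{Lem}

\begin{proof}
For $\chi\bmod q$ put $u_\chi(n)=\chi(n)\Lambda(n)-\delta_\chi$, where
$\delta_\chi=1$ for the principal character and $\delta_\chi=0$ otherwise.
Under GRH we have, for $1\le x,Y\le X$,
\begin{equation}
\sum_{n\le x}u_\chi(n)\ll X^{1/2}\LL^2,\qquad
\int_0^X\Big|\sum_{v<n\le v+Y}u_\chi(n)\Big|^2dv\ll XY\LL^4 .
\label{eq:4.1}
\end{equation}
For the first bound see \cite[\S20]{Dav}. The second is a weak form of the
Selberg--Prachar estimate \cite{Pra}; see also the proof of
\cite[Lemma~6]{SV}. Gallagher's lemma \cite[Lemma~1]{Gal} with $Y=1/(2\xi)$
gives
\[
\int_{-\xi}^{\xi}\Big|\sum_{n\le X}u_\chi(n)e(n\eta)\Big|^2d\eta
\ll\xi^2\int_{-Y}^{X}\Big|\sum_{\substack{v<n\le v+Y\\1\le n\le X}}
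u_\chi(n)\Big|^2dv\ll\xi X\LL^4 .
\]
Here we used the second bound in \eqref{eq:4.1} for $0\le v\le X-Y$, and the
first for the other $v$, which form a set of measure at most $2Y$. Finally
\[
\Delta(q,a,\eta)=\frac1{\varphi(q)}\sum_{\chi\bmod q}\chi(a)
\mathfrak g(\overline\chi)\sum_{n\le X}u_\chi(n)e(n\eta)+O(X^{1/2}),
\]
where the Gauss sums satisfy $|\mathfrak g(\chi)|^2\le q$. The lemma follows
from the orthogonality of characters.
\end{proof}

Next we recall the large sieve and its dual form \cite[\S27]{Dav}.

\begin{Lem}
\label{l:4.2}
If $\|\zeta_i-\zeta_{i'}\|\ge\delta>0$ for $i\ne i'$, then for arbitrary
complex coefficients
\begin{align*}
\sum_i\Big|\sum_{j=1}^Lx_je(j\zeta_i)\Big|^2
&\ll(L+\delta^{-1})\sum_j|x_j|^2,\\
\sum_{j=1}^L\Big|\sum_ix_ie(j\zeta_i)\Big|^2
&\ll(L+\delta^{-1})\sum_i|x_i|^2 .
\end{align*}
\end{Lem}

\begin{Lem}
\label{l:4.3}
For $\alpha\in\mm$ we have
$\sum_{d\le X^{3/5}}\min(X/d,\|d\alpha\|^{-1})\ll X^{3/5}\LL$.
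\end{Lem}

This is Vinogradov's lemma \cite[\S25]{Dav}, since every $\alpha\in\mm$
satisfies $|\alpha-a/q|\le q^{-2}$ with $(a,q)=1$ and
$X^{2/5}<q\le X^{3/5}$.

\begin{Lem}
\label{l:4.4}
Let $\Pi\subset\mathbb R^4$ be the plane spanned by the rows of an integer
$2\times4$ matrix, and let $h_1,h_2$ be two non-zero $2\times2$ minors of
this matrix. Then $\Pi$ contains $O(1+R^2/\hgt(h_1,h_2))$ primitive integer
vectors of length at most $R$.
\end{Lem}

\begin{proof}
The minors formed from two independent integer vectors in $\Pi$ are integers
proportional to those of the given matrix. So one of them is at least
$\hgt(h_1,h_2)$ in absolute value, and the same holds for the area spanned by
the two vectors. If both vectors have length at most $R$, the angle between
their lines is therefore at least $\hgt(h_1,h_2)/R^2$. Each line contains at
most two primitive vectors.
\end{proof}

\begin{Lem}
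\label{l:4.5}
Let $\mathcal T$ be the set of squarefree $t\le D$ having no prime factor
greater than $y$. Then
\[
\Big|\rho(k,y)-\sum_{t\mid k,\ t\in\mathcal T}\mu(t)\Big|\le\tau(k)^2/y .
\]
\end{Lem}

\begin{proof}
Without the condition $t\le D$ the sum would equal $\rho(k,y)$. With
$\sigma=1/\log y$, the number of omitted terms is at most
\[
D^{-\sigma}\prod_{p\mid k,\ p\le y}(1+p^\sigma)\le y^{-1}\prod_{p\mid k}4 .
\qedhere
\]
\end{proof}

\section{Major arcs. Mean values on the minor arcs}
\label{s:5}

We begin with the classical range of $P$, where no $m$ has to be excluded.

\begin{Lem}
\label{l:5.1}
If $X^{2/5}\le P\le X^{1/2}\LL^{-4}$ and $1\le m\le X$, then
\[
R_1(m,P)=\SSS(m)m+O(X/\LL),\qquad R_1'(m,P)=\SSS(m)(X-m)+O(X/\LL).
\]
\end{Lem}

\begin{proof}
The arcs are disjoint, and by Lemma~\ref{l:4.1} the integral of $|\Delta|^2$
over them is $O(P^2\LL^4)$. Hence we may replace $S$ by
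$\mu(q)T(\eta)/\varphi(q)$ with an error
$O(P\LL^2\|S\|_2+P^2\LL^4)=O(X/\LL)$. Since $T(\eta)\ll\|\eta\|^{-1}$, what
remains of $R_1(m,P)$ is
\[
\sum_{q\le P}\frac{\mu^2(q)c_q(m)}{\varphi^2(q)}
\Big(m+O\Big(\frac{qX}P\Big)\Big)=\SSS(m)m+O\Big(\frac{X^{1+o(1)}}P\Big).
\]
Here $c_q(m)$ is Ramanujan's sum, and we used $|c_q(m)|\le(q,m)$. For $R_1'$
the factor $m$ is replaced by $X-m$.
\end{proof}

It is essential in the next lemma that $k$ may be very large.

\begin{Lem}
\label{l:5.2}
For integers $1\le k\le X^3$ and for $1\le H\le X^{1/3}$ we have
\begin{equation}
\int\limits_{\substack{\alpha\in\mm\\ \|k\alpha\|\le1/H}}|S(\alpha)|^2d\alpha
\ll\frac{X\LL^5}H,\qquad
\int_\mm\frac{|S(\alpha)|^2\,d\alpha}{1+H^2\|k\alpha\|^2}\ll\frac{X\LL^5}H .
\label{eq:5.1}
\end{equation}
\end{Lem}

\begin{proof}
The second bound follows from the first by a dyadic decomposition of
$\|k\alpha\|$. In the first we may assume $H\ge2$. Then $\alpha=a/q+\eta$
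with $q\mid k$, $(a,q)=1$ and $|\eta|\le1/(kH)$. By Lemma~\ref{l:4.1} the
terms $\Delta$ contribute
\[
\ll\sum_{q\mid k}\frac q{kH}X\LL^4\ll\frac{X\LL^5}H .
\]
As $\alpha\in\mm$, we have $q>X^{2/5}$ or $|\eta|>X^{-3/5}/q$. In both cases
the integral of $|T(\eta)|^2$ is $O(qX^{3/5})$. So the terms
$\mu(q)T(\eta)/\varphi(q)$ contribute
$\ll X^{3/5}\sum_{q\mid k}q/\varphi(q)\ll X^{2/3}\le X/H$.
\end{proof}

For intervals, an estimate of the following kind is due to Kaczorowski,
Perelli and Pintz \cite{KPP}.

\begin{Lem}
\label{l:5.3}
If $\nu$ is supported on an arithmetic progression in $[1,X^2]$ with at most
$X^{2/5}$ terms, then
\[
\int_\mm|S(\alpha)\widehat\nu(\alpha)|^2d\alpha
\ll X^{6/5}\LL^5\|\nu\|_2^2 .
\]
\end{Lem}

\begin{proof}
Let $k\le X^2$ be the difference of the progression. Then
$|\widehat\nu(\alpha)|=|\Psi(k\alpha)|$, where $\Psi$ is a trigonometric
polynomial of length at most $X^{2/5}$ whose coefficients are the values of
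$\nu$. Divide $\TT$ into $\lceil X^{2/5}\rceil$ equal arcs $I_j$.
Lemma~\ref{l:4.2} gives $\sum_j\sup_{I_j}|\Psi|^2\ll X^{2/5}\|\nu\|_2^2$.

By Dirichlet's theorem there is for each $j$ a $q\le X^{1/5}$ such that
$\|q\gamma\|\le2X^{-1/5}$ for all $\gamma\in I_j$. We apply
Lemma~\ref{l:5.2} with $qk$ in place of $k$. It shows that the integral of
$|S|^2$ over those $\alpha\in\mm$ with $k\alpha\in I_j$ is
$O(X^{4/5}\LL^5)$. Multiplying the two bounds proves the lemma.
\end{proof}

\section{Dissection of {\boldmath$S(\alpha)$}}
\label{s:6}

For $1\le n\le X$ let
\[
f_1(n)=\rho(n,z),\qquad
f_2(n)=\sum_{\substack{n=pk\\ z<p<k}}\rho(k,z),
\]
and let both functions vanish elsewhere. Put $\lambda=1+\LL^{-3}$. We call a
pair $A=z\lambda^i$, $B=z\lambda^j$, with integers $0\le i<j$,
\emph{admissible} if
\begin{equation}
A^2B\le XD^{-100},\qquad AB^2\le X .
\label{eq:6.1}
\end{equation}
There are $O(\LL^8)$ such pairs. For each of them let $\mathcal A$ and
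$\mathcal B$ be the (disjoint) sets of primes in $(A,\lambda A]$ and
$(B,\lambda B]$, and put
\begin{equation}
I=\Big(B^2,\frac X{\lambda A}\Big],\qquad
f_{A,B}(n)=\sum_{\substack{n=apk,\ pk\in I\\
a\in\mathcal A,\ p\in\mathcal B}}\rho(k,z).
\label{eq:6.2}
\end{equation}

\begin{Lem}
\label{l:6.1}
Summing over the admissible pairs, we have
\begin{equation}
S=\LL\Big(\widehat f_1-\widehat f_2+2\sum_{A,B}\widehat f_{A,B}\Big)+S_0,
\qquad\|S_0\|_2^2\ll\Xi .
\label{eq:6.3}
\end{equation}
\end{Lem}

\begin{proof}
Let $g=\sum f_{A,B}$. An integer $n\le X$ has at most three prime factors
greater than $z$, so $f_1$, $f_2$ and $g$ are bounded. Also
$\sum_{p\le X}(\LL-\log p)^2\ll X/\LL$. It is therefore enough to show that
$f_1-f_2+2g$ agrees with the characteristic function of the primes at all but
$O(X\LL_2^8\LL^{-3})$ integers $n\le X$.

We discard the $O(X/z)$ integers which are at most $z$ or are divisible by
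the square of a prime $p>z$. For the remaining $n$, both functions vanish
unless $p(n)>z$. If $p(n)>z$, then $f_1(n)-f_2(n)$ equals $1$, $0$ or $-2$
according as $n$ has one, two or three prime factors. Since $k>1$ in
\eqref{eq:6.2}, we have $g(n)=0$ in the first two cases.

Let $n=p_1p_2p_3$ with $z<p_1<p_2<p_3$, and suppose that
\begin{equation}
n\le X/\lambda,\qquad \min(p_2/p_1,\,p_3/p_2)>\lambda^2,\qquad
p_1^2p_2\le XD^{-100}.
\label{eq:6.4}
\end{equation}
Then $(a,p,k)=(p_1,p_2,p_3)$ occurs in \eqref{eq:6.2} for exactly one
admissible pair. No other arrangement occurs, because \eqref{eq:6.2} forces
$a<p<\lambda^2k$. Hence $g(n)=1$, as required.

The first two conditions in \eqref{eq:6.4} fail for $O(X\LL^{-3})$ of these
$n$; for the second we use $\sum_{z<p\le X}1/p\ll1$. If the third fails, then
$p_3<D^{100}p_1$, and both $p_1$ and $p_2$ lie in
$[X^{1/3}D^{-200},X^{1/3}D^{200}]$. The sum of $1/p$ over this interval is
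$O(\LL_2^4/\LL)$, and there are $O(X/(p_1p_2\LL))$ choices of $p_3$. This
gives $O(X\LL_2^8\LL^{-3})$ integers.
\end{proof}

We call $f_1$, $f_2$ and the $f_{A,B}$ \emph{blocks}. Every block $f$
satisfies
\[
\widehat f(\alpha)=\sum_{d\in\mathcal D}\sum_{k\in I_d}\rho(k,z)e(dk\alpha)
\]
with intervals $I_d\subseteq(0,X/d]$. Here $\mathcal D$ is $\{1\}$, the set
of primes in $(z,X^{1/2}]$, or the set of products $ap$, respectively. In
each case an integer in $[1,X]$ has $O(1)$ divisors in $\mathcal D$.
Buchstab's identity and Lemma~\ref{l:4.5} give
\begin{equation}
\widehat f=F_1-F_2+F_3,
\label{eq:6.5}
\end{equation}
where
\begin{align}
F_1(\alpha)&=\sum_{t\in\mathcal T}\mu(t)\sum_{d\in\mathcal D}\
\sum_{k:\ tk\in I_d}e(dtk\alpha),\label{eq:6.6}\\
F_2(\alpha)&=\sum_{y<p\le z}\ \sum_{d\in\mathcal D}\
\sum_{\substack{k:\ pk\in I_d\\ p(k)\ge p}}e(pdk\alpha),\label{eq:6.7}\\
\|F_3\|_2^2&\ll y^{-2}\sum_{n\le X}\tau(n)^4\ll X\LL^{15}y^{-2}.
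\label{eq:6.8}
\end{align}

\section{Main Lemma. Removal of short progressions}
\label{s:7}

\begin{MLem}
There is an absolute constant $C_0$ with the following property. Let $\ve>0$,
$K\ge1$ and $X\ge X_0(\ve,K)$. If $\nu$ is a probability measure on the
integers in $[1,X^2]$ with $\|\nu\|_2^2\le X^{-1/4-\ve}$, then
\[
\int\limits_{\substack{\alpha\in\mm\\ |\widehat\nu(\alpha)|\ge\LL^{-K}}}
|S(\alpha)|^2d\alpha\le C_0\,\Xi .
\]
\end{MLem}

The proof occupies Sections~\ref{s:7}--\ref{s:10}. If some arithmetic
progression with at most $X^{2/5}$ terms has measure greater than
$X^{-1/100}$, we subtract from $\nu$ its restriction to this progression. We
repeat the step with the remaining measure as long as possible. This gives
\[
\nu=\nu_0+\nu_1+\dots+\nu_r,\qquad r\le X^{1/100}.
\]
The $\nu_i$ have disjoint supports, Lemma~\ref{l:5.3} applies to
$\nu_1,\dots,\nu_r$, and $\nu_0$ gives measure at most $X^{-1/100}$ to every
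progression with at most $X^{2/5}$ terms. By the Cauchy--Schwarz inequality,
\begin{equation}
\int_\mm|S|^2|\widehat\nu-\widehat\nu_0|^2d\alpha
\ll rX^{6/5}\LL^5\|\nu\|_2^2\ll X^{24/25}\LL^5 .
\label{eq:7.1}
\end{equation}
From now on we put
\[
w(h)=\sum_n\nu_0(n)\nu_0(n+h),\qquad
W(\alpha)=\widehat w(\alpha)=|\widehat\nu_0(\alpha)|^2\le1 .
\]
The function $w$ is even, non-negative and supported in $[-X^2,X^2]$. For all
integers $h$ and $g\ne0$ it satisfies
\begin{equation}
\sum_nw(n)\le1,\qquad w(h)\le X^{-1/4-\ve},\qquad
\sum_{|j|\le X^{2/5}}w(gj)\le3X^{-1/100}.
\label{eq:7.2}
\end{equation}

\section{Effect of the small prime factors}
\label{s:8}

\begin{Lem}
\label{l:8.1}
Let $y\le Y\le z$, and let $\mathcal P$ be the set of primes in $(Y,2Y]$.
Suppose that $F(\alpha)=\sum_{p\in\mathcal P}x_p\widehat\beta(p\alpha)$,
where $|x_p|\le1$, $|\beta(b)|\le1$, and $\beta$ is supported in $[1,X/Y]$.
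Then
\[
\int_\mm W|SF|\,d\alpha\ll X\LL^3y^{-1/2}.
\]
\end{Lem}

\begin{proof}
Put $v(k)=\sum_{p\in\mathcal P}w(pk)$. A non-zero $h$ with $|h|\le X^2$ has
$O(\LL)$ prime factors, so \eqref{eq:7.2} gives
\begin{equation}
v(0)\ll X^{-\ve},\qquad\sum_{k\ne0}v(k)\ll\LL .
\label{eq:8.1}
\end{equation}
Let
\[
G(\theta)=\widehat v(\theta)=\sum_{p\in\mathcal P}\frac1p
\sum_{j\bmod p}W\Big(\frac{\theta+j}p\Big)\ge0,\qquad
G^*(\alpha)=\frac1Y\sum_{p\in\mathcal P}G(p\alpha).
\]
For every measurable $\Phi\ge0$ on $\TT$, the substitution $\theta=p\alpha$
shows that
\begin{equation}
\sum_{p\in\mathcal P}\int_\TT W(\alpha)\Phi(p\alpha)\,d\alpha
=\int_\TT G(\theta)\Phi(\theta)\,d\theta .
\label{eq:8.2}
\end{equation}
If $W(\alpha)>0$, then $G(p\alpha)>0$ for all $p\in\mathcal P$, and the
Cauchy--Schwarz inequality gives
\[
|F(\alpha)|^2\le YG^*(\alpha)\sum_{p\in\mathcal P}
\frac{|\widehat\beta(p\alpha)|^2}{G(p\alpha)} .
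\]
Hence, by \eqref{eq:8.2},
\begin{equation}
\int_{W>0}\frac{W|F|^2}{G^*}\,d\alpha\le Y\|\beta\|_2^2\le X .
\label{eq:8.3}
\end{equation}
Since $G\ge0$, we can majorize $G^*$ by means of the Fej\'er kernel of order
$J=\lceil4Y\rceil$:
\[
G^*(\alpha)\le\frac2Y\sum_{|n|<J}\Big(1-\frac{|n|}J\Big)G(n\alpha)
\ll\sum_k\frac{v(k)}{1+Y^2\|k\alpha\|^2}.
\]
Only $|k|\le X^2$ occur here. So \eqref{eq:8.1} and Lemma~\ref{l:5.2} yield
\begin{equation}
\int_\mm G^*|S|^2d\alpha\ll X^{1-\ve}\LL+X\LL^6/Y\ll X\LL^6/y .
\label{eq:8.4}
\end{equation}
As $W\le1$, the lemma follows from \eqref{eq:8.3}, \eqref{eq:8.4} and the
Cauchy--Schwarz inequality.
\end{proof}

We apply this to \eqref{eq:6.7}. For fixed $d$ and $k$, the conditions there
restrict $p$ to an interval $J_{d,k}\subseteq[1,X]$. The part of $F_2$ with
$Y<p\le2Y$ is therefore
\[
\int_0^1\sum_{p\in\mathcal P}e(p\theta)\widehat\beta_\theta(p\alpha)\,d\theta,
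\qquad
\beta_\theta(b)=\sum_{\substack{dk=b\\ d\in\mathcal D}}\
\sum_{j\in J_{d,k}}e(-j\theta)\quad(1\le b\le X/Y).
\]
We have $\beta_\theta(b)\ll\min(X,\|\theta\|^{-1})$, and the integral of this
bound is $O(\LL)$. Summing over $O(\LL)$ values of $Y$, we obtain for every
block
\begin{equation}
\int_\mm W|SF_2|\,d\alpha\ll X\LL^5y^{-1/2}.
\label{eq:8.5}
\end{equation}

\section{Effect of the products of three primes}
\label{s:9}

For the blocks $f_{A,B}$ the variable $d$ in \eqref{eq:6.6} can be almost as
large as $X^{2/3}$, so Lemma~\ref{l:4.3} does not suffice. We use instead

\begin{Lem}
\label{l:9.1}
Let $A,B$ be an admissible pair, with $\mathcal A$, $\mathcal B$ and $I$ as
in \eqref{eq:6.2}, and let $t\in\mathcal T$. Put
\[
\beta^*(b)=\mathbf 1_{t\mid b}\sum_{p\in\mathcal B}
\Big(\mathbf 1_{p\mid b}-\frac1p\Big),\qquad
\beta=\mathbf 1_I\,\beta^*,\qquad
F^{(t)}(\alpha)=\sum_{a\in\mathcal A}\widehat\beta(a\alpha).
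\]
Then
\[
\int_\TT W|F^{(t)}|^2d\alpha\ll XD^{-12}.
\]
\end{Lem}

\begin{proof}
By \eqref{eq:6.1} we have
\begin{equation}
X^{1/4}\le A\le X^{1/3},\qquad B>X^{1/4},\qquad AB\le X^{2/3}.
\label{eq:9.1}
\end{equation}
A non-zero integer of size $O(X^2)$ has $O(1)$ prime factors in
$\mathcal A\cup\mathcal B$. In particular $\beta^*(b)\ll1$ for
$1\le b\le X^2$. The integral in the lemma equals
\begin{equation}
Q=\sum_{a,a'\in\mathcal A}\ \sum_{b,b'}w(ab-a'b')\beta(b)\beta(b').
\label{eq:9.2}
\end{equation}

\medskip\noindent\emph{Step 1. The graph.}
Let
\[
\mathcal V=\{(a,c):a\in\mathcal A,\ c\in\ZZ,\ a\nmid c\},\qquad
\mathcal V_I=\{(a,c)\in\mathcal V:c\in I\},
\]
so that $|\mathcal V_I|\ll X$. For $u=(a,c)$ and $v=(a',c')$ in $\mathcal V$
write $[u,v]=ac'-a'c$. These vectors are primitive and have positive first
coordinate, so $[u,v]=0$ only for $u=v$. Define a symmetric matrix by
\[
M(u,v)=w([u,v])\ \text{ if }a\ne a',\qquad M(u,v)=0\ \text{ if }a=a'.
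\]
Given $u$ and $h=[u,v]$, the congruence $a'c\equiv-h\pmod a$ determines
$a'\in\mathcal A$, and hence $v$. So the row sums of $M$ are at most $1$. We
shall use repeatedly that the norm on $\ell^2(\mathcal V)$ of a symmetric
matrix with non-negative entries is at most the supremum of its row sums.

Put $\psi(a,c)=\beta(c)$, so that $\|\psi\|_2^2\ll X$. Taking $u=(a,b')$ and
$v=(a',b)$, we see that $\langle\psi,M\psi\rangle$ is the sum \eqref{eq:9.2}
without the terms in which $a=a'$, $a\mid b'$ or $a'\mid b$. In these terms
$h=ab-a'b'$ is divisible by $a$ or by $a'$. There are $O(X)$ terms with
$h=0$. For a given $h\ne0$, the prime dividing $h$ can be chosen in $O(1)$
ways. There are then $O(X/A)$ terms with $a=a'$, and $O(A\cdot X/A^2)$ terms
with $a\ne a'$. By \eqref{eq:7.2} and \eqref{eq:9.1},
\begin{equation}
Q=\langle\psi,M\psi\rangle+O(X^{3/4}).
\label{eq:9.3}
\end{equation}

The entry $M^2(u,u')$ is a sum over walks $u,v,u'$. Write $M^2=N+N'$, where
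$N$ collects the walks with $\hgt([u,v],[v,u'])>X^{2/5}$ and $N'$ the others.
Both matrices are symmetric, with non-negative entries and row sums at most
$1$. By \eqref{eq:7.2} the row sums of $N'$ are in fact at most
\[
\sum_{h\ne0}w(h)\sum_{g\mid h}\ \sum_{|j|\le X^{2/5}}w(gj)\ll X^{-1/200}.
\]
Consequently
\begin{equation}
|\langle\psi,M\psi\rangle|^2\le\|\psi\|_2^2\,\langle\psi,M^2\psi\rangle
\ll X^{3/2}\|N\psi\|_2+X^{2-1/200}.
\label{eq:9.4}
\end{equation}

\medskip\noindent\emph{Step 2. Closed walks of length four.}
The shear $(a,c)\mapsto(a,c+a)$ preserves $\mathcal V$ and $[u,v]$, hence
also $M$ and $N$. We claim that
\begin{equation}
\sum_{\substack{u=(a,c)\in\mathcal V\\ 0<c<a}}N^2(u,u)
\ll A^2X^{-2/5+o(1)}.
\label{eq:9.5}
\end{equation}
The left side counts closed walks $v_i=(a_i,c_i)$, $i\bmod4$, with
$0<c_1<a_1$. Such a walk has weight $w(h_1)w(h_2)w(h_3)w(h_4)$, where
$h_i=[v_i,v_{i+1}]\ne0$, and it satisfies $\hgt(h_1,h_2)>X^{2/5}$. The last
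condition excludes $v_1=v_3$.

If $v_2=v_4$, then $h_3=-h_2$ and $h_4=-h_1$. These walks contribute
\[
\ll A^2\Big(\sum_hw(h)^2\Big)^2\le A^2X^{-1/2}.
\]

For the other walks we fix $h_1,\dots,h_4$. Pl\"ucker's relation reads
\[
[v_1,v_3]\,[v_2,v_4]=h_1h_3-h_2h_4 ,
\]
and both factors on the left are non-zero. So there are $X^{o(1)}$
possibilities for them. Each possibility fixes all six minors of the matrix
with rows $\mathbf a=(a_1,\dots,a_4)$ and $(c_1,\dots,c_4)$, and therefore
the plane spanned by the rows. The vector $\mathbf a$ lies in this plane and
has length $O(A)$. It is primitive, since $a_1$ and $a_2$ are distinct
primes. By Lemma~\ref{l:4.4} and \eqref{eq:9.1} the number of choices for
$\mathbf a$ is
\[
\ll1+A^2X^{-2/5}\ll A^2X^{-2/5}.
\]
Finally $\mathbf a$ and the $h_i$ determine the walk, because
$a_2c_1\equiv-h_1\pmod{a_1}$. Summing over the $h_i$ with their weights
proves \eqref{eq:9.5}.

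The interval $I$ contains $O(X/A^2)$ integers from each class modulo $a$.
Thus \eqref{eq:9.5} implies
\begin{equation}
\sum_{u\in\mathcal V_I}N^2(u,u)\ll X^{3/5+o(1)}.
\label{eq:9.6}
\end{equation}

\medskip\noindent\emph{Step 3. The large sieve.}
If $p\in\mathcal B$ and $a\in\mathcal A$, then $ta$ has an inverse
$\overline{ta}$ modulo $p$. Put
\[
\psi_{p,r}(a,c)=\frac1p\,\mathbf 1_I(c)\,\mathbf 1_{t\mid c}\;
e\Big(\frac{r\,\overline{ta}\,c}p\Big).
\]
The operator $(U\phi)(a,c)=\phi(a,c+ta)$ is unitary and commutes with $N$.
For $j\ge1$ we have
\begin{align*}
(U^j\psi)(a,c)&=\mathbf 1_I(c+jta)\,\beta^*(c+jta),\\
\sum_{p\in\mathcal B}\sum_{r=1}^{p-1}e\Big(\frac{jr}p\Big)\psi_{p,r}(a,c)
&=\mathbf 1_I(c)\,\beta^*(c+jta).
\end{align*}
Let $L=\lfloor XA^{-2}D^{-50}\rfloor$, which is positive by \eqref{eq:6.1}.
For $1\le j\le L$ these two functions differ at $O(A^2Lt)=O(XD^{-49})$ points
of $\mathcal V$, and they are bounded there. The fractions $r/p$ are distinct
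and at least $(2B)^{-2}$ apart modulo $1$. We apply the second inequality of
Lemma~\ref{l:4.2} at each point of $\mathcal V$ and obtain
\begin{align}
\|N\psi\|_2^2&=\frac1L\sum_{j=1}^L\|NU^j\psi\|_2^2\label{eq:9.7}\\
&\ll\Big(1+\frac{B^2}L\Big)\sum_{p\in\mathcal B}\sum_{r=1}^{p-1}
\|N\psi_{p,r}\|_2^2+XD^{-49}.\nonumber
\end{align}

We add the terms with $r=0$ and expand the squares. The sum over $r\bmod p$
detects the condition $\overline{ta}\,c\equiv\overline{ta'}\,c'\pmod p$, that
is, $p\mid[u,v]$. Hence
\[
\sum_{p\in\mathcal B}\sum_{r=1}^{p-1}\|N\psi_{p,r}\|_2^2
\le\sum_{u,v\in\mathcal V_I}N^2(u,v)
\sum_{\substack{p\in\mathcal B\\ p\mid[u,v]}}\frac1p .
\]
The terms with $u=v$ give $O(X^{3/5+o(1)})$ by \eqref{eq:9.6}. Each edge of
the graph changes $c/a$ by at most $X^2/A^2$. So in the other non-zero terms
we have $0<|[u,v]|\ll X^2$, and the inner sum is $O(1/B)$. Since the row sums
of $N^2$ are at most $1$, these terms give $O(X/B)$.

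Inserting this into \eqref{eq:9.7} and using \eqref{eq:9.1} and
\eqref{eq:6.1}, we find
\begin{align*}
\|N\psi\|_2^2
&\ll\Big(1+\frac{A^2B^2D^{50}}X\Big)\Big(X^{3/5+o(1)}+\frac XB\Big)+XD^{-49}\\
&\ll X^{14/15+o(1)}+A^2BD^{50}+XD^{-49}\ll XD^{-49}.
\end{align*}
Now \eqref{eq:9.3} and \eqref{eq:9.4} give $Q\ll XD^{-49/4}$.
\end{proof}

\section{Proof of the Main Lemma}
\label{s:10}

We first estimate $F_1$. For the blocks $f_1$ and $f_2$ the products $dt$ in
\eqref{eq:6.6} are distinct and at most $X^{1/2}D$. So Lemma~\ref{l:4.3}
gives $F_1\ll X^{3/5}\LL$ on $\mm$. For a block $f_{A,B}$ we have
\[
F_1(\alpha)=\sum_{t\in\mathcal T}\mu(t)F^{(t)}(\alpha)
+\Big(\sum_{p\in\mathcal B}\frac1p\Big)\sum_{t\in\mathcal T}\mu(t)
\sum_{a\in\mathcal A}\ \sum_{k:\ tk\in I}e(atk\alpha).
\]
By Lemma~\ref{l:4.3} the last term is again $O(X^{3/5}\LL)$ on $\mm$. Since
$\int_\TT W\,d\alpha=w(0)\le X^{-1/4}$, Lemma~\ref{l:9.1} shows that for
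every block
\[
\int_\mm W|F_1|^2d\alpha\ll D^2\cdot XD^{-12}+X^{19/20}\LL^2\ll XD^{-10}.
\]
We combine this with \eqref{eq:6.8} and \eqref{eq:8.5}, use the
Cauchy--Schwarz inequality, and sum over the $O(\LL^8)$ blocks in
\eqref{eq:6.3}. The result is
\begin{equation}
\int_\mm W\,|S|\,|S-S_0|\,d\alpha\ll X\LL^{O(1)}y^{-1/2}.
\label{eq:10.1}
\end{equation}

Let $\Gamma=\{\alpha\in\mm:|\widehat\nu_0(\alpha)|\ge\LL^{-K}/2\}$ and
$\mathcal J=\int_\Gamma|S|^2d\alpha$. On $\Gamma$ we have $4\LL^{2K}W\ge1$.
So for $X\ge X_0(\ve,K)$ it follows from \eqref{eq:10.1} that
\[
\mathcal J\le\int_\Gamma|SS_0|\,d\alpha
+4\LL^{2K}\int_\mm W|S|\,|S-S_0|\,d\alpha
\le\mathcal J^{1/2}\|S_0\|_2+\Xi .
\]
By Lemma~\ref{l:6.1} this gives $\mathcal J\ll\Xi$, with an absolute implied
constant.

If $\alpha\in\mm\setminus\Gamma$ and $|\widehat\nu(\alpha)|\ge\LL^{-K}$, then
$|\widehat\nu(\alpha)-\widehat\nu_0(\alpha)|\ge\LL^{-K}/2$. By
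\eqref{eq:7.1} the integral of $|S|^2$ over these $\alpha$ is
$O(X^{24/25}\LL^{2K+5})$, which is at most $\Xi$ for large $X$. This proves
the Main Lemma.\qed

\section{Proofs of Theorems 1--3}
\label{s:11}

We begin with Theorem~\ref{t:2}. We may assume that $\mathcal F$ is non-empty
and that $X$ is large in terms of $s$ and $\ve$. We apply Lemma~\ref{l:5.1}
with $P=X^{2/5}$. It shows that for every $m\in\mathcal F$ there are
$P\in[X^{2/5},X^{1/2}]$ and $\Phi\in\{S^2,|S|^2\}$ such that
\begin{equation}
\Big|\int_{\MM(P)\cap\mm}\Phi(\alpha)e(-m\alpha)\,d\alpha\Big|>(C-1)\Xi .
\label{eq:11.1}
\end{equation}
The integral is real, by the symmetry $\alpha\mapsto-\alpha$.

Divide the values of $P$ into $O(\LL^2)$ classes according to the integer
part of $\LL X^{-1}\int_{\MM(P)}|S|^2d\alpha$. The sets $\MM(P)$ increase
with $P$, so within one class the integral in \eqref{eq:11.1} varies by at
most $X/\LL$. Hence there is a subset $\mathcal F'\subseteq\mathcal F$ with
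$|\mathcal F'|\gg|\mathcal F|\LL^{-2}$ such that, for one fixed $P$ and one
fixed $\Phi$, the integrals belonging to $m\in\mathcal F'$ all have the same
sign and exceed $(C-2)\Xi$ in absolute value.

Let $\sigma$ be the uniform probability measure on $\mathcal F'$. Averaging
over $m$ gives
\[
(C-2)\Xi\le\int_\mm|S|^2|\widehat\sigma|\,d\alpha
\le\int\limits_{\substack{\alpha\in\mm\\ |\widehat\sigma(\alpha)|\ge\LL^{-2}}}
|S|^2d\alpha+O(X/\LL).
\]
The $s$-fold convolution $\nu$ of $\sigma$ is supported in $[1,X^2]$, and
$\widehat\nu=\widehat\sigma^{\,s}$. If $C\ge C_0+4$, the conclusion of the
Main Lemma with $K=2s$ is therefore false for $\nu$. So its hypothesis must
fail, which means that
\[
X^{-1/4-\ve}<\|\nu\|_2^2=\frac{T_s(\mathcal F')}{|\mathcal F'|^{2s}}
\ll_s\LL^{4s}\,\frac{T_s(\mathcal F)}{|\mathcal F|^{2s}} .
\]
As $\ve>0$ is arbitrary, Theorem~\ref{t:2} follows. Taking $s=1$ and
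$\mathcal F=\mathcal E(X)$, so that $T_1(\mathcal F)=|\mathcal F|$, we obtain
Theorem~\ref{t:1}.

For Theorem~\ref{t:3} let $\mathcal F=\mathcal E(X)\cap\phi(\ZZ)$. If
$\phi(x)-\phi(x')=h\ne0$, then $x-x'$ divides $h$, and each value of $x-x'$
leaves at most $k-1$ values of $x$. Thus
$T_2(\mathcal F)\ll_kX^{o(1)}|\mathcal F|^2$, and Theorem~\ref{t:2} with
$s=2$ gives $|\mathcal F|^2\ll X^{1/4+2\ve}$.\qed

\section{Conclusion}
\label{s:12}

The range of $P$ in Theorem~\ref{t:1} is complete, but the exceptional set is
expected to be much smaller. The Hardy--Littlewood conjectures predict that
the Corollary holds without exceptions. We have not been able to prove even
$|\mathcal E(X)|\ll X^\ve$.

The exponent $1/4$ is forced by two steps of the proof. Lemma~\ref{l:8.1}
removes only primes smaller than the number of exceptions, and for
$z<X^{1/4}$ the products of four primes would appear in Lemma~\ref{l:6.1}.
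Section~\ref{s:9} does not treat these. The size of the error term $\Xi$
comes from the products of three nearly equal primes, which the first
condition in \eqref{eq:6.1} excludes.

\begin{thebibliography}{ACPP}

\bibitem[ACPP]{ACPP} I. Alth\"ofer, D. Chen, A. Perelli and J. Pintz, The
exceptional set of Goldbach numbers among polynomial values,
arXiv:2611.09386.

\bibitem[Ban]{Ban} W. D. Banks, The Alp\"oge--Claude proof of the Riemann
hypothesis, arXiv:2612.09198.

\bibitem[BKW]{BKW} J. Br\"udern, K. Kawada and T. D. Wooley, Additive
representation in thin sequences, II: The binary Goldbach problem,
{\it Mathematika} {\bf 47} (2000), 117--125.

\bibitem[Dav]{Dav} H. Davenport, {\it Multiplicative Number Theory}, 3rd ed.,
Springer, 2000.

\bibitem[Gal]{Gal} P. X. Gallagher, A large sieve density estimate near
$\sigma=1$, {\it Invent. Math.} {\bf 11} (1970), 329--339.

\bibitem[HL]{HL} G. H. Hardy and J. E. Littlewood, Some problems of `Partitio
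Numerorum' V, {\it Proc. London Math. Soc.} (2) {\bf 22} (1924), 46--56.

\bibitem[KPP]{KPP} J. Kaczorowski, A. Perelli and J. Pintz, A note on the
exceptional set for Goldbach's problem in short intervals, {\it Monatsh.
Math.} {\bf 116} (1993), 275--282; corrigendum, {\bf 119} (1995), 215--216.

\bibitem[LL]{LL} H. Li and Z. Liu, Fourth moments of prime exponential sums
and exceptional sets for sums and differences of primes, arXiv:2610.26756.

\bibitem[MRT]{MRT} K. Matom\"aki, M. Radziwi\l\l\ and T. Tao, Correlations of
the von Mangoldt and higher divisor functions I, {\it Proc. London Math.
Soc.} (3) {\bf 118} (2019), 284--350.

\bibitem[Mik]{Mik} H. Mikawa, On prime twins, {\it Tsukuba J. Math.}
{\bf 15} (1991), 19--29.

\bibitem[MV]{MV} H. L. Montgomery and R. C. Vaughan, The exceptional set in
Goldbach's problem, {\it Acta Arith.} {\bf 27} (1975), 353--370.

\bibitem[OAI1]{OAI1} OpenAI, The quasi-Riemann hypothesis: a zero-free
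half-plane $\mathrm{Re}\,s>7/8$, preprint, 2026.

\bibitem[OAI2]{OAI2} OpenAI, The Poisson--Dirichlet law for prime
predecessors, preprint, 2026.

\bibitem[PP]{PP} A. Perelli and J. Pintz, On the exceptional set for
Goldbach's problem in short intervals, {\it J. London Math. Soc.} (2)
{\bf 47} (1993), 41--49.

\bibitem[Pin]{Pin} J. Pintz, A new explicit formula in the additive theory of
primes with applications I, arXiv:1804.05561.

\bibitem[PA]{PA} J. Pintz and I. Alth\"ofer, The Goldbach exceptional set: an
exponent of $7/12$ and conditional refinements, arXiv:2610.15559.

\bibitem[Pra]{Pra} K. Prachar, Generalisation of a theorem of A. Selberg on
primes in short intervals, in: {\it Topics in Number Theory} (Debrecen,
1974), North-Holland, 1976, 267--280.

\bibitem[SV]{SV} B. Saffari and R. C. Vaughan, On the fractional parts of
$x/n$ and related sequences II, {\it Ann. Inst. Fourier} {\bf 27} (1977),
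no.~2, 1--30.

\end{thebibliography}

\end{document}
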